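\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmq}[thm]{Remark}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\K{\mathcal{K}}
\def\F{\mathcal{F}}
\def\W{\mathcal{W}}
\def\D{\mathcal{D}}
\def\I{\mathsf{I}}
\def\S{\mathfrak{S}}

\title{Kolmogorov property and large time dynamics of the radial cubic wave equation in $3D$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the defocusing cubic wave equation on $\R^3$, with radial data distributed according to its infinite volume Gibbs measure, is a Kolmogorov system at every temperature. In particular the flow is ergodic and mixing of all orders, and every absolutely continuous law returns to equilibrium. The equation carries no damping, no noise and no small parameter, and no integrable structure is used. The proof combines an integration by parts along light cones with a unique continuation property produced by the focusing of thermal fluctuations at the origin.
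\end{abstract}
\paragraph{Classification:} 28D05, 35L71, 37A25, 37A35, 60H07, 82C05.
\tableofcontents

\section{Introduction}
The cubic wave equation
\begin{equation}\label{NLW}
\partial_t^2u-\Delta u+u^3=0,\qquad (t,x)\in\R\times\R^3,
\end{equation}
is the massless case of the cubic Klein-Gordon equation. For real radial solutions we set $r=|x|$ and $v=ru$, and obtain
\begin{equation}\label{eq}
\partial_t^2v-\partial_r^2v+\frac{v^3}{r^2}=0,\qquad v(t,0)=0.
\end{equation}
Up to a factor $4\pi$, the Hamiltonian is
\[
H=\int_0^\infty\Big(\frac12(\partial_tv)^2+\frac12(\partial_rv)^2+U(v)\Big)dr,\qquad U(v)=\frac{v^4}{4r^2}.
\]
We also write $f=f(v)=v^3/r^2$ and $V=3v^2/r^2$.

This paper studies the ergodic properties of \eqref{eq} under the Gibbs measure $\mu$, formally given by $e^{-H}$. We fix $\sigma=9/20$. The phase space $\mathcal X$ consists of the data $(v_0,\partial_rB)$, where $v_0,B\in C^\sigma_{loc}([0,\infty))$ vanish at $0$. Its Borel structure is that of locally uniform convergence.

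Let $\gamma_{R,z}$ be the law of the Brownian bridge from $0$ to $z$ on $[0,R]$, weighted by $\exp(-\int_0^RU\,dr)$ and normalized. Thus $\gamma_{R,0}$ is the position part of the Gibbs measure in the ball of radius $R$ with Dirichlet condition. It has a limit $\gamma$ as $R\to\infty$. Under $\mu$, the function $v_0$ has law $\gamma$ and $B$ is an independent Brownian motion. Equation \eqref{eq} defines a global flow $\phi_t$ on $\mathcal X$ which preserves $\mu$. The construction of $\mu$ and its invariance are due to Xu \cite{Xu}. We include short proofs, because we need further properties of the measure.

\subsection{Ergodicity for Hamiltonian PDEs: Motivations and approaches}
Several invariant measures are known for cubic wave and Klein-Gordon equations in three dimensions. Gibbs measures were obtained for radial data in a ball \cite{BT,dS,BB} and in the whole space \cite{Xu}, and, after renormalization, on the torus \cite{BDNY}. Sy \cite{Sy} constructed invariant measures on $H^2\times H^1$ by a fluctuation-dissipation limit.

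As explained in \cite{Sy}, such measures are sought in order to describe the large time dynamics. Invariance gives recurrence and the existence of time averages. It does not identify these averages, and it does not say whether a perturbed state relaxes. For that one needs ergodicity and mixing. The published results that we know of are of the following kinds.

\paragraph{Linear and integrable equations.}
For linear wave equations, see \cite{DK}. McKean and Vaninsky \cite{MV} conjectured ergodicity for nonlinear wave equations on the line, and McKean \cite{McK} proved it for the sinh-Gordon equation. Zhang and Liu \cite{ZL} recently proved that the KdV flow on the line is mixing for white noise, as conjectured in \cite{KMV}. These proofs rest on explicit solvability or on complete integrability.

\paragraph{Systems in contact with a reservoir.}
Jak\v si\'c and Pillet \cite{JP} proved return to equilibrium for finitely many nonlinear degrees of freedom coupled to a linear field; see also \cite{EPR}. Unique ergodicity is known for some nonlinear wave equations to which damping and white noise have been added \cite{To}.

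\paragraph{The present setting.}
Equation \eqref{eq} is of neither kind. In particular, the far field cannot be treated as a linear reservoir. Under $\mu$ we have $|v|\lesssim r^{1/3}$ in probability, against $r^{1/2}$ for the free field. So $\mu$ is singular with respect to the Gaussian measure, and the nonlinearity shapes the field at all large distances.

\subsection{Statement of the main result and comments}
\begin{thm}\label{main}
For every $t\neq0$, the map $\phi_t$ is a Kolmogorov automorphism of $(\mathcal X,\mu)$. Consequently:
\begin{itemize}
\item the flow is ergodic;
\item it is mixing of all orders: for bounded measurable $G_1,\dots,G_n$,
\[
\int\prod_{i=1}^nG_i\circ\phi_{t_i}\,d\mu\longrightarrow\prod_{i=1}^n\int G_i\,d\mu\qquad\text{as }\min_{i\ne j}|t_i-t_j|\to\infty;
\]
\item every $G\in L^2(\mu)$ of mean zero has an absolutely continuous spectral measure.
\end{itemize}
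\end{thm}

\begin{rmq}
The scaling $v(\lambda t,\lambda r)$ preserves \eqref{eq} and multiplies $H$ by $\lambda$. The theorem therefore holds at every temperature.
\end{rmq}

\begin{cor}\label{return}
Let $\nu\ll\mu$ be a probability measure and let $G$ be bounded and measurable. Then
\[
\lim_{t\to\pm\infty}\int G\circ\phi_t\,d\nu=\int G\,d\mu,\qquad
\lim_{T\to\infty}\frac1T\int_0^TG\circ\phi_t\,dt=\int G\,d\mu\quad\nu\text{-a.s.}
\]
This applies in particular when one adds to the Gibbs data any compactly supported radial element of $H^1(\R^3)\times L^2(\R^3)$, however large.
\end{cor}

We deduce Theorem \ref{main} from a statement about light cones. Let $v$ be the solution with data of law $\mu$, and consider the completed $\sigma$-algebras
\begin{align*}
\F^+_s&=\sigma\big(v(t,r):t-r\ge s\big),&\F^-_s&=\sigma\big(v(t,r):t+r\le s\big),\\
\D_R&=\sigma\big(v(t,r):r+|t|\le R\big),&\W_R&=\sigma\big(v(t,r):r-|t|\ge R\big).
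\end{align*}

\begin{thm}\label{cones}
For every $R>0$ we have $\F^+_R\cap\F^-_{-R}\subset\W_R$.
\end{thm}

In words, a quantity that can be read both in the future cone and in the past cone does not depend on the data in the ball between them.

The proof has two parts. Let $G$ be an observable of the future cone, assumed only to be bounded. In Section \ref{sect_ibp} we show that, once averaged over the exterior of the ball, $G$ is differentiable with respect to the interior data. Moreover its gradient is a quadratic polynomial in the outgoing Brownian signal, with $H^1$ coefficients. This rests on the bound $V\lesssim r^{-4/3}$, which is integrable along light rays.

If $G$ is also an observable of the past cone, its gradient is a solution of the linearized equation that has this form both before and after passing through the origin. In Section \ref{sect_uc} we show that such a solution vanishes. Indeed, focusing creates a nonlocal quadratic expression in the signal, multiplied by the value of the linearized field at the origin.

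The use of causality to produce a Kolmogorov filtration is in the spirit of \cite{JP}. The integration by parts along adapted directions is Bismut's \cite{Bi}. Section \ref{sect_uc} borrows the ideas of controlled paths \cite{Gu} and of true roughness \cite{HP,FS}.

Radial symmetry, infinite volume and the absence of mass are all used. The corresponding questions for a positive mass, for bounded domains and for the measures of \cite{Sy} are not settled here.

Throughout, $\|\cdot\|_k$ is the $L^k$ norm of a random variable.

\section{Entropy theorems and their consequences}
Let $T$ be an automorphism of a standard probability space. Its Pinsker algebra $\Pi(T)=\Pi(T^{-1})$ is generated by the finite partitions of zero entropy. We use the following classical facts; see \cite{RS}, \cite[\S\S12--14]{Ro} and \cite{CFS}.

\begin{thm}[Rokhlin, Sinai]\label{RS}
\begin{enumerate}
\item If a $\sigma$-algebra $\mathcal A$ satisfies $T^{-1}\mathcal A\subset\mathcal A$, and $\bigvee_nT^n\mathcal A$ is the full $\sigma$-algebra, then $\Pi(T)\subset\bigcap_nT^{-n}\mathcal A$.
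\item $T$ is a Kolmogorov automorphism if and only if $\Pi(T)$ is trivial. It is then mixing of all orders and has Lebesgue spectrum on the functions of mean zero.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{return}, given Theorem \ref{cones}]
Let $t>0$. We have $\phi_t^{-1}\F^\pm_s=\F^\pm_{s+t}$, and each of the two families of cones exhausts space-time. Applying Theorem \ref{RS} to $\phi_t$ and to $\phi_{-t}$, we find
\[
\Pi(\phi_t)\subset\bigcap_{R>0}\big(\F^+_R\cap\F^-_{-R}\big)\subset\bigcap_{R>0}\W_R.
\]
The last $\sigma$-algebra is trivial by Proposition \ref{measure} below. So $\phi_{\pm t}$ are Kolmogorov automorphisms.

Mixing of all orders passes from integer to real times, because $\{G\circ\phi_s:0\le s\le1\}$ is compact in $L^2(\mu)$. A spectral measure of the flow is absolutely continuous because its image modulo $2\pi$ is.

The corollary follows from mixing, after truncating $d\nu/d\mu$, and from Birkhoff's theorem. Its last assertion follows from \eqref{density} and the Cameron-Martin theorem.
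\end{proof}

\section{Global wellposedness in null coordinates}\label{sect_gwp}
Set $a=(t+r)/2$ and $b=(t-r)/2$, so that $r=a-b$. We write $v[a,b]=v(a+b,a-b)$, and denote derivatives in $a,b$ by subscripts. Equation \eqref{eq} becomes $v_{ab}=-f(v)$. We need three boundary value problems. Each is posed on a compact region $Q$, and $v^0$ denotes the free wave with the given data.
\begin{itemize}
\item[(C)] $Q=\{t\ge0,\ r\ge0,\ t+r\le T\}$, with Cauchy data in $\mathcal X$. Here $v^0=y(a)-y(b)$, where $y(\pm r/2)=\frac12(B(r)\pm v_0(r))$.
\item[(T)] $Q=\{b_0\le b\le a\le a_1\}$, with $X=v[\cdot,b_0]\in C^\sigma$ given and $X(b_0)=0$. Here $v^0=X(a)-X(b)$.
\item[(R)] $Q=[a_0,a_1]\times[b_0,b_1]$, where $b_1\le a_0$, with $v$ given on the two past sides. Here $v^0=v[a,b_0]+v[a_0,b]-v[a_0,b_0]$.
\end{itemize}
We also use their images under time reversal. In all three cases the problem reads
\begin{equation}\label{integral}
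v+\K f(v)=v^0,\qquad \K g[a,b]=\iint_{Q\cap\{b\le a'\le a,\ b'\le b\}}g\,da'db'.
\end{equation}
We solve it in the Banach space $\mathcal B(Q)$ of continuous functions such that $\|v\|_Q=\sup_Q|v|/r^\sigma$ is finite.

Let $g$ be continuous for $r>0$, with $|g|\le r^{3\sigma-2}$. The integral of $|g|$ over a null segment of length $\delta$ is $O(\delta^{3\sigma-1})$. Hence $\K g\in C^1(Q)$, and
\begin{equation}\label{Kest}
|\K(g1_E)|\le C\,r\,\delta^{3\sigma-1}\qquad\text{for }E=\{t_0\le t\le t_0+\delta\}\text{ or }E=\{r\le\delta\}.
\end{equation}

\subsection{A-priori analysis}
\begin{lem}\label{apriori}
Any solution of \eqref{integral} in $\mathcal B(Q\cap\{t\le t_*\})$ satisfies $|v-v^0|\le Cr^{1/2}$, where $C$ depends only on $Q$ and $\|v^0\|_Q$.
\end{lem}
\begin{proof}
The function $w=v-v^0$ is $C^1$. With $U=U(w)$, it satisfies
\[
w_{ab}+f(w)=e,\qquad |e|\le C\big(r^{\sigma-1}\sqrt U+r^{3\sigma-2}\big).
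\]
We use a multiplier of Morawetz type \cite{Mo}. Let $p_\pm=p_0\pm r^{1/4}$, where the constant $p_0$ is such that $p_-\ge1$ on $Q$. Set
\[
P=\tfrac12p_+w_a^2+p_-U,\qquad \tilde P=\tfrac12p_-w_b^2+p_+U,\qquad \mathsf e=w_a^2+w_b^2+U.
\]
Multiplying the equation by $p_+w_a+p_-w_b$ gives
\[
\partial_bP+\partial_a\tilde P+r^{-3/4}\Big(\frac{w_a^2+w_b^2}8+\frac72U\Big)=e\,(p_+w_a+p_-w_b)\le Cr^{\sigma-1}\mathsf e+Cr^{5\sigma-3}.
\]
Since $\sigma-1>-3/4=5\sigma-3$, for $\lambda$ large we get
\[
\partial_b(e^{-\lambda t}P)+\partial_a(e^{-\lambda t}\tilde P)\le Cr^{-3/4}.
\]
Integrate over $Q\cap\{a\le a_*,\,b\le b_*\}$. There is no flux through the past boundary, where $w$ has zero data, nor through the axis, where $P=\tilde P$. Therefore $\int_{a\le a_*}w_a[a,b_*]^2da\le C$. The segment of integration has length at most $a_*-b_*$, and $w$ vanishes at its initial point. We conclude by the Cauchy-Schwarz inequality.
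\end{proof}

\subsection{Existence and uniqueness}
\begin{prop}\label{gwp}
For each $v^0\in\mathcal B(Q)$, equation \eqref{integral} has a unique solution $v\in\mathcal B(Q)$, and $v-v^0\in C^1(Q)$. The map $v^0\mapsto v$ is $C^1$. Its differential sends $\eta^0$ to the unique solution $\eta\in\mathcal B(Q)$ of $\eta+\K(V\eta)=\eta^0$, and $\eta-\eta^0\in C^1(Q)$. In case {\rm(R)},
\begin{equation}\label{gronwall}
\sup_Q|\eta|\le\sup_Q|\eta^0|\,\exp\iint_QV\,da\,db.
\end{equation}
\end{prop}
\begin{proof}
By \eqref{Kest}, a solution known for $t\le t_0$ extends uniquely, by contraction, to $t\le t_0+\delta$. The step $\delta$ depends only on the norm of that solution and on $\|v^0\|_Q$, so it is uniform by Lemma \ref{apriori}. The same stepping inverts $\eta\mapsto\eta+\K(V\eta)$. The inverse function theorem gives the $C^1$ dependence, and \eqref{gronwall} is Gronwall's inequality.
\end{proof}

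Case (C) defines the flow $\phi_t$ on $\mathcal X$. By finite speed of propagation, $\D_R$ is generated by the data on $[0,R]$, and $\W_R$ by the variables $v_0(r)$ and $B(r)-B(R)$ for $r\ge R$. By case (T), $\F^\pm_s$ is generated by the values of $v$ on the boundary of the corresponding cone.

\section{Invariant measure and estimates}
\subsection{Step 1: Construction and tail triviality}
\begin{prop}\label{measure}
As $\Lambda\to\infty$, the laws $\gamma_{\Lambda,0}$ converge, in total variation on each bounded interval, to a law $\gamma$. On $[0,R]$, its density with respect to Wiener measure is
\begin{equation}\label{density}
\Omega(R,v(R))\exp\Big(-\int_0^RU(v)\,dr\Big),
\end{equation}
where $\Omega$ is smooth and positive on $(0,\infty)\times\R$, and each $\Omega(R,\cdot)$ is bounded. The $\sigma$-algebra $\bigcap_R\W_R$ is $\mu$-trivial.
\end{prop}
\begin{proof}
Let $\mathsf p(r,z;r',z')$ be the Feynman-Kac kernel of $U$, and let $\mathsf p_0(r,z)=\mathsf p(0,0;r,z)$. The law $\gamma_{\Lambda,0}$ has the form \eqref{density} with
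\[
\Omega_\Lambda(r,z)=\mathsf p(r,z;\Lambda,0)/\mathsf p_0(\Lambda,0),\qquad\int\mathsf p_0(r,z)\Omega_\Lambda(r,z)\,dz=1.
\]
By Pr\'ekopa's theorem (see \cite{BL}), the even function $\Omega_\Lambda(r,\cdot)$ is log-concave, hence nonincreasing in $|z|$. So its integral over $[-1,1]$ and its supremum outside $[-1,1]$ are bounded uniformly in $\Lambda$. Since $\mathsf p$ is dominated by the heat kernel, $\Omega_\Lambda$ is uniformly bounded on $(0,r-1]\times\R$.

These functions solve $\partial_r\Omega+\frac12\partial_z^2\Omega=U\Omega$. By interior parabolic estimates, every sequence $\Lambda\to\infty$ has a subsequence along which they converge in $C^\infty_{loc}$. Dominated convergence gives a limit law $\gamma$ of the form \eqref{density}, and the Feynman-Kac formula gives $\Omega>0$.

The Brascamp-Lieb inequality \cite{BL} states that an even log-concave weight on a centered Gaussian measure does not increase the absolute moments of order $k\ge1$ of linear functionals. Thus, under $\gamma_{\Lambda,0}$ and under $\gamma$,
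\begin{equation}\label{BL}
\|v(r)-v(r')\|_k\le\sqrt{k|r-r'|}.
\end{equation}

Under $\gamma_{R,z}$, the reversed path $Z_s=v(R-s)$ solves
\[
dZ=\partial_z\log\mathsf p_0(R-s,Z)\,ds+dW.
\]
By Pr\'ekopa's theorem again, $e^{z^2/2r}\mathsf p_0(r,z)$ is log-concave in $z$, that is, $\partial_z^2\log\mathsf p_0\le-1/r$. Using the same $W$, we can therefore couple $\gamma_{R,z}$ and $\gamma_{R,0}$ so that the paths differ by at most $|z|r/R$ at each $r$. If $\Theta$ is a bounded Lipschitz function of finitely many values of the path, it follows from \eqref{BL} that
\[
\Big\|\E_\gamma[\Theta\mid v(r),\,r\ge R]-\int\Theta\,d\gamma_{R,0}\Big\|_1\le C_\Theta R^{-1/2}.
\]
So $\gamma$ does not depend on the subsequence. Moreover $\E[\Theta\Theta'\mid\W_R]\to\E[\Theta\Theta']$ for every bounded function $\Theta'$ of finitely many values of $B$. This gives the tail triviality.
\end{proof}

We record two consequences of \eqref{density}. First, $\gamma$ is the law of a diffusion:
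\begin{equation}\label{sde}
dv=\theta(r,v)\,dr+dW,\qquad\theta=\partial_z\log\Omega.
\end{equation}
Second, let $\varphi$ be continuous and piecewise smooth, with compact support in $(0,\infty)$. The conditional laws of $\gamma$ on the lines $v+\R\varphi$ have smooth positive densities, with logarithmic derivative $-\S(\varphi)$, where
\[
\S(\varphi)=\int\varphi'\,dv+\int\varphi f(v)\,dr.
\]
Integrating by parts on these lines gives
\begin{equation}\label{ibp}
\E\,\partial_\varphi\Theta=\E[\Theta\,\S(\varphi)]
\end{equation}
whenever $\Theta\in L^2$ is $C^1$ along them and $\partial_\varphi\Theta\in L^1$.

\subsection{Step 2: Statistical controls}
\begin{prop}\label{moments}
Under $\gamma$, for all $k\ge1$ and $r>0$,
\begin{equation}\label{third}
\|v(r)\|_k\le C(kr)^{1/3}.
\end{equation}
For every $r_0>0$ and $k\geq 1$,
\begin{equation}\label{drift}
\sup_{r\ge r_0}\Big(\|\theta(r,v(r))\|_k+\Big\|\int_{r_0}^rf(v)\,dr'\Big\|_k\Big)<\infty.
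\end{equation}
\end{prop}
\begin{proof}
For \eqref{third} we may take $k\ge4$ even and, by \eqref{BL}, $kr\ge8$. Set $\rho=(kr)^{1/3}$ and $h=r/\rho\le r/2$, so that $kh=\rho^2$. Suppose that $N=\|v(r)\|_k\ge10\rho$. For $|r'-r|\le h$, \eqref{BL} and H\"older's inequality give
\[
\E[v(r)^{k-3}v(r')^3]\ge N^k-N^{k-3}\big((N+\rho)^3-N^3\big)\ge N^k/2.
\]
Apply \eqref{ibp} to $\Theta=v(r)^{k-3}$ and to the tent function $\varphi$ of height $1$ on $[r-h,r+h]$. We obtain
\[
\frac h{8r^2}N^k\le kN^{k-4}+\frac{2\rho}hN^{k-3}.
\]
This reads $(N/\rho)^4\le8+16N/\rho$, which contradicts $N\ge10\rho$.

Together with \eqref{BL}, this proves
\begin{equation}\label{Vest}
\|V(r)\|_k\le C\min\big(k\,r^{-1},\ k^{2/3}r^{-4/3}\big),\qquad\|f(v(r))\|_k\le Ck\,r^{-1}.
\end{equation}
Now let $\varphi=1$ on $[r_0,r]$, with linear ramps of length $r_0/2$ on both sides. Taking $\Theta=\S(\varphi)^{2k-1}$ in \eqref{ibp}, with $k$ an integer, gives
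\[
\|\S(\varphi)\|_{2k}^2\le(2k-1)\Big\|\int(\varphi'^2+\varphi^2V)\,dr'\Big\|_k.
\]
The right side is bounded uniformly in $r$. So is the contribution of the ramps to $\S(\varphi)$, by \eqref{BL} and \eqref{Vest}. This bounds $\int_{r_0}^rf$.

Finally, express $\Omega(r,\cdot)$ in terms of $\Omega(r+1,\cdot)$ by the Feynman-Kac formula, and differentiate in $z$ by shifting the path along $r'\mapsto r+1-r'$. We find
\[
\theta(r,v(r))=\E\Big[v(r+1)-v(r)-\int_r^{r+1}(r+1-r')f(v)\,dr'\ \Big|\ v(r)\Big],
\]
which is bounded in $L^k$ for $r\ge r_0$.
\end{proof}

\subsection{Step 3: Invariance and the law on null paths}
\begin{prop}
The measure $\mu$ is invariant under $\phi_t$.
\end{prop}
\begin{proof}
On $[0,n]$ with Dirichlet conditions, replace $f$ by $f_n(v)=v\min(v^2/r^2,L_n^2)$. Choose $L_n\ge n$ so large that the position part of the associated Gibbs measure is within $1/n$ of $\gamma_{n,0}$ in total variation. The truncated equation is globally Lipschitz in $L^2\times H^{-1}$. Its Galerkin approximations converge, and Liouville's theorem shows that its Gibbs measure is invariant \cite{Fr,Zh}. Let $v_n$ be the stationary solution.

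The truncated potential is even and convex, so \eqref{BL} holds for $v_n(t,\cdot)$. Hence $\|f_n(v_n(t,r))\|_k\le C_kr^{-1/2}$. Fix a region $Q$ of type (C). The integral equation gives $\|v_n(p)-v_n(p')\|_k\le C_k|p-p'|^{1/2}$ on $Q$. By Kolmogorov's criterion, $\|v_n\|_Q$ is bounded in probability.

By Proposition \ref{measure}, the data can be coupled so that $v_n^0=v^0$ on $Q$ with probability tending to $1$. On this event
\[
v_n+\K f(v_n)=v^0+\K\big(f(v_n)-f_n(v_n)\big).
\]
The last integrand is supported in $\{r^{1-\sigma}\le\|v_n\|_Q/L_n\}$. By \eqref{Kest}, the last term tends to $0$ in $\mathcal B(Q)$, in probability. Thus $v_n\to v$ by Proposition \ref{gwp}, and $v$ is stationary in time.
\end{proof}

In particular, \eqref{third} and \eqref{Vest} hold at every point of space-time. The law of $v$ is also invariant under time reversal.

\begin{prop}\label{null}
Let $\tau:[0,\infty)\to\R$ be continuous and piecewise linear, with slopes $\pm1$. Then $Z(r)=v(\tau(r),r)$ has law $\gamma$.
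\end{prop}
\begin{proof}
Let $r$ range over a compact subset of $(0,\infty)$. D'Alembert's formula, \eqref{sde} and Proposition \ref{moments} give, in every $L^k$ and uniformly in $r$,
\begin{align*}
v(\pm h,r+h)-v(0,r)&=\tfrac12\big(v_0(r+2h)-v_0(r)\big)\pm\tfrac12\big(B(r+2h)-B(r)\big)+O(h^2)\\
&=\sqrt h\,\mathcal N+h\,\theta(r,v_0(r))+o(h).
\end{align*}
Here $\mathcal N$ is a standard Gaussian variable independent of $\D_r$. For $g\in C_c^\infty(\R)$, set $\mathcal A_rg=\frac12g''+\theta(r,\cdot)g'$. Taylor's formula yields
\[
\E\big[g(v(\pm h,r+h))-g(v(0,r))\mid\D_r\big]=h\,\mathcal A_rg(v(0,r))+o(h)\quad\text{in }L^1.
\]
By stationarity the same holds after translation by $\tau(r)$ in time. The translate of $\D_r$ contains $\sigma(Z(r'):r'\le r)$. Summing over finer and finer partitions, we see that $g(Z(r))-\int_{r_0}^r\mathcal A_{r'}g(Z(r'))\,dr'$ is a martingale for $r\ge r_0>0$.

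By stationarity, $Z(r_0)$ has the law of $v_0(r_0)$. Uniqueness in the martingale problem for \eqref{sde} identifies the law of $Z$ on $[r_0,\infty)$. It remains to let $r_0\to0$.
\end{proof}

\section{Observables of a light cone, control of their gradient}\label{sect_ibp}
Fix $R=2\ell>0$. The $\sigma$-algebras $\D_R$, $\W_R$, $\F_R^+$ and $\F^-_{-R}$ correspond respectively to the regions
\[
\mathcal T=\{-\ell\le b\le a\le\ell\},\qquad\{a\ge\ell,\ b\le-\ell\},\qquad\{b\ge\ell\},\qquad\{a\le-\ell\}.
\]
The incoming and outgoing signals of the triangle $\mathcal T$ are
\[
X(a)=v[a,-\ell],\qquad Y(b)=v[\ell,b],\qquad a,b\in[-\ell,\ell].
\]
Each of them generates $\D_R$. We have $X(-\ell)=Y(\ell)=0$ and $X(\ell)=Y(-\ell)=v_0(R)$. By Proposition \ref{gwp}, $X+Y\in C^1$. By Proposition \ref{null}, the law of $X$ is equivalent to Wiener measure.

For $h\in C_c^\infty(-\ell,\ell)$, let $\eta^h$ be the derivative of $v|_{\mathcal T}$ when $X$ varies in the direction $h$. It is $C^1$, it vanishes on the axis, and
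\[
\eta^h_{ab}=-V\eta^h,\qquad\eta^h[\cdot,-\ell]=h.
\]
For a bounded measurable function $F(X)$, we write $\partial_hF=F'$ if, for almost every $X$, the function $\tau\mapsto F'(X+\tau h)$ is locally integrable and is the distributional derivative of $\tau\mapsto F(X+\tau h)$. The conditional laws on these lines have continuous positive densities. So $F'$ is unique up to a null set, and it depends only on the class of $F$.

\begin{defi}
A function $c\in L^{1/(1-\sigma)}(-\ell,\ell)$ is \emph{controlled} if
\[
c=\alpha_0+\alpha_1X+\alpha_2X^2\qquad\text{with }\alpha_0,\alpha_1,\alpha_2\in H^1_{loc}(-\ell,\ell).
\]
Since $X+Y\in C^1$, one may equivalently use $Y$ in place of $X$.
\end{defi}

A \emph{cylinder function} is a bounded $C^1$ function, with bounded gradient, of finitely many values of $v$. We fix a cylinder function $\Psi$ whose points lie in $[\ell,L]\times[-L,-\ell]$ for some $L>\ell$. In this section, constants may depend on $\ell$ and $\Psi$.

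\begin{prop}\label{gradient}
Let $G$ be bounded, and let $F(X)=\E[G\Psi\mid\D_R]$.
\begin{enumerate}
\item If $G$ is $\F_R^+$-measurable, there is a $\D_R$-measurable random function $c^+$, almost surely controlled, such that for all $h\in C_c^\infty(-\ell,\ell)$
\[
\partial_hF=\int_{-\ell}^\ell c^+(b)\,\eta^h[\ell,b]\,db.
\]
\item If $G$ is $\F^-_{-R}$-measurable, there is such a function $c^-$ with
\[
\partial_hF=\int_{-\ell}^\ell c^-(a)\,h(a)\,da.
\]
\end{enumerate}
\end{prop}

\begin{proof}
In Steps 1 to 3, $G=g(v[a_1,\ell],\dots,v[a_N,\ell])$ is a cylinder function with $a_i>\ell$, and $A>\max(L,a_1,\dots,a_N)$. The point is to obtain bounds that depend neither on $A$ nor on the gradient of $g$.

\medskip
\textbf{Step 1: The linearized equation in a null strip.}
Let $\Sigma=\{a\ge\ell,\ -L\le b\le\ell\}$ and
\[
M=\exp\iint_\Sigma V\,da\,db.
\]
The function $r^{-4/3}$ is integrable on $\Sigma$, so \eqref{Vest} gives $\|\log M\|_k\le Ck^{2/3}$. Hence $M$ has moments of all orders.

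Let $Z$ be the restriction of $v$ to the null path which leaves the axis along $b=-\ell$, and turns at $a=A$ to follow the line $a=A$ with $b$ decreasing. Parametrized by $r$, it has law $\gamma$. Its initial piece is $X$, and we call $\hat Z$ the rest. The conditional law of $\hat Z$ given $X$ depends only on $X(\ell)$.

By the time-reversed problem (R) on $[\ell,A]\times[-L,-\ell]$, $\Psi$ is a $C^1$ function of $\hat Z$. By \eqref{gronwall}, for a variation $\zeta$ of $\hat Z$,
\begin{equation}\label{dPsi}
|\partial_\zeta\Psi|\le CM\sup|\zeta|.
\end{equation}

By problem (R) on $[\ell,A]\times[-\ell,\ell]$, $G$ is a $C^1$ function of $(Y,\hat Z)$. To compute its differential, write $\I\kappa(a)=\int_\ell^a\kappa$ and $V^b=V[\cdot,b]$. Let $S(b_2,b_1)$ be the propagator of the linear equation
\[
\partial_be=-\I(V^be)\quad\text{in }C([\ell,A]).
\]
It is defined for all $b_1,b_2\in[-\ell,\ell]$, in either order, and its norm is at most $M$. Set $\lambda(e)=\sum_i\partial_ig\cdot e(a_i)$.

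Consider a variation $(\dot Y,\zeta)$ of $(Y,\hat Z)$, with $\dot Y(\pm\ell)=0$ and $\zeta|_{a=\ell}=0$. If $\eta$ is the linearized solution, then $e=\eta[\cdot,b]-\dot Y(b)$ satisfies $\partial_be=-\I(V^be)-\dot Y(b)\,\I V^b$. By Duhamel's formula, the variation of $G$ is
\begin{equation}\label{dG}
\lambda\big(S(\ell,-\ell)\zeta\big)-\int_{-\ell}^\ell\dot Y(b)\,\lambda\big(S(\ell,b)\I V^b\big)\,db.
\end{equation}

Define
\[
\mathcal L_b(\kappa)=\E\big[\Psi\,\lambda(S(\ell,b)\I\kappa)\mid\D_R\big],\qquad c^+(b)=-\mathcal L_b(V^b).
\]
Along a line $X+\tau h$ the conditional law of $\hat Z$ does not change, and $\dot Y=\eta^h[\ell,\cdot]$ is bounded locally uniformly in $\tau$. Also
\[
\int_{-\ell}^\ell|\lambda(S(\ell,b)\I V^b)|\,db\le C_gM\log M\in L^1.
\]
We may therefore integrate \eqref{dG} in $\tau$ and use Fubini's theorem on almost every line. This gives the formula for $\partial_hF$ in assertion 1.

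\medskip
\textbf{Step 2: Integration by parts.}
Call a continuous process $\kappa$ on $[\ell,A]$ \emph{adapted} if $\kappa(a)$ is a function of $(v[a',-\ell])_{a'\le a}$. For such a process, we claim that
\begin{equation}\label{key}
\|\mathcal L_b(\kappa)\|_2\le C\|G\|_4\,[\kappa],\qquad[\kappa]=\int_\ell^A\|\kappa(a)\|_{16}\,da+\Big(\int_\ell^A\|\kappa(a)\|_{16}^2\,da\Big)^{1/2},
\end{equation}
where $C$ does not depend on $G$, $A$ or $b$.

Set $\zeta=S(-\ell,b)\I\kappa$. It vanishes at $a=\ell$. It is adapted, because each $V^{b'}$ is adapted and the equation defining $S$ is of Volterra type in $a$. That equation also gives
\[
\sup|\zeta|\le M\int|\kappa|,\qquad|\zeta'(a)|\le|\kappa(a)|+M\,\bar V(a)\int|\kappa|,
\]
where $\bar V(a)=\int_{-\ell}^\ell V[a,b']\,db'$. By \eqref{Vest},
\[
\|\bar V(a)\|_k\le C_k\min\big((a-\ell)^{-1/3},(a-\ell)^{-4/3}\big),
\]
and this function belongs to $L^1\cap L^2(\ell,\infty)$.

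We view $\zeta$ as a function of $r=a+\ell$. We extend it by $0$ for $r\le R$, and bring it linearly back to $0$ on $[A+\ell,A+\ell+1]$. By H\"older's inequality, the resulting adapted variation of $Z$ satisfies
\begin{equation}\label{zeta}
\int\|\zeta'(r)\|_8\,dr+\Big(\int\|\zeta'(r)\|_8^2\,dr\Big)^{1/2}\le C[\kappa].
\end{equation}
Using \eqref{sde} for the path $Z$, we write
\begin{equation}\label{score}
\S(\zeta)=\int\zeta'\,dW+\int\zeta'(r)\Big(\theta(r,Z(r))-\int_R^rf(Z)\,dr'\Big)dr.
\end{equation}
The Burkholder-Davis-Gundy inequality, \eqref{drift} and \eqref{zeta} give $\|\S(\zeta)\|_4\le C[\kappa]$. Similarly, \eqref{dPsi} gives $\|\partial_\zeta\Psi\|_4\le C[\kappa]$.

Formula \eqref{ibp} holds with $\zeta$ in place of $\varphi$ and with $\Theta=\Theta_0(X)G\Psi$, for any bounded $\Theta_0$. To see this, suppose first that $\zeta'$ is a bounded simple adapted process on $[R,A+\ell]$. Then $\zeta=\sum_j\xi_j\varphi_j$, where $\varphi_j$ is deterministic and vanishes on $[0,r_j]$, and $\xi_j$ depends only on $Z|_{[0,r_j]}$. So $\xi_j$ is constant in the direction $\varphi_j$, and we can apply \eqref{ibp} to $\xi_j\Theta$ and sum over $j$. The general case follows by approximation in the norm \eqref{zeta}. Both sides are continuous for this norm, by \eqref{score} and because $|\partial_\zeta\Theta|\le C_{g,\Theta_0}M\sup|\zeta|$.

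By \eqref{dG} and the choice of $\zeta$, we have $\partial_\zeta G=\lambda(S(\ell,b)\I\kappa)$. Hence
\[
\mathcal L_b(\kappa)=\E\big[G\,\big(\Psi\,\S(\zeta)-\partial_\zeta\Psi\big)\mid\D_R\big],
\]
which proves \eqref{key}.

\medskip
\textbf{Step 3: The structure of $c^+$.}
On the line of height $b$ in the strip we have $r\ge\ell-b$. By \eqref{Vest}, $[V^b]\le C(\ell-b)^{-1/2}$, so that
\begin{equation}\label{cbound}
\|c^+(b)\|_2\le C\|G\|_4\,(\ell-b)^{-1/2}.
\end{equation}
Let $\tilde v[a,b]=v[a,b]-Y(b)$. For $b<\ell$ this function is $C^1$ in $b$, with $\partial_b\tilde v=-\I f(v)$. We have
\[
V^b=\sum_{j=0}^2Y(b)^j\kappa_j^b,\qquad\kappa_j^b=3\binom2j\frac{\tilde v[\cdot,b]^{2-j}}{r^2}.
\]
Since $Y$ is $\D_R$-measurable, it follows that $c^+=\sum_j\alpha_jY^j$ with $\alpha_j(b)=-\mathcal L_b(\kappa_j^b)$. From $\partial_bS(\ell,b)e=S(\ell,b)\I(V^be)$ we get
\[
\alpha_j'(b)=-\mathcal L_b\big(\partial_b\kappa_j^b+V^b\,\I\kappa_j^b\big).
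\]

Let $b$ range over a compact interval $I_0\subset(-\ell,\ell)$, so that $r$ is bounded below. By \eqref{third} and \eqref{Vest}, $\|\tilde v\|_k\le C_kr^{1/3}$ and $\|\partial_b\tilde v\|_k\le C_k\log(2+r)$. The three processes $\kappa_j^b$, $\partial_b\kappa_j^b$ and $V^b\I\kappa^b_j$ are therefore $O(r^{-4/3})$ in $L^{16}$. They are adapted, so \eqref{key} gives
\begin{equation}\label{abound}
\E\|\alpha_j\|^2_{H^1(I_0)}\le C_{I_0}\|G\|_4^2.
\end{equation}

\medskip
\textbf{Step 4: Passage to the limit.}
The $\sigma$-algebra $\F_R^+$ is generated by $(v[a,\ell])_{a>\ell}$. So a bounded $\F_R^+$-measurable $G$ is the limit in $L^4$ of cylinder functions $G_n$ as above.

Apply \eqref{cbound} and \eqref{abound} to $G_n-G_m$. The coefficients $\alpha_{j,n}$ converge in $L^2(\mu;H^1(I_0))$ for every $I_0$. Since $p=1/(1-\sigma)<2$, the functions $c_n^+$ converge in $L^p(\mu\otimes db)$. Their limit $c^+$ is thus almost surely controlled.

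The corresponding $F_n$ converge to $F$ in $L^1$. Along a subsequence, $|F_n-F|$ and $\int|c_n^+-c^+|\,db$ tend to zero in $L^1_{loc}(d\tau)$ on almost every line $X+\tau h$. So the formula for $\partial_hF$ passes to the limit, which proves assertion 1.

Time reversal is the map $(a,b)\mapsto(-b,-a)$. It preserves the law of $v$, and it exchanges the two cones and the two signals. About the variation of $Y$ we used only that it is a $C^1$ curve of boundary data with fixed end values. The same proof therefore applies to the curve $X+\tau h$, and gives assertion 2.
\end{proof}

\section{Unique continuation from the origin}\label{sect_uc}
For $s\in(-\ell,\ell)$, let $\mathcal E_s$ be the set of functions $c$ that have, as $b\to s$, an expansion
\[
c(b)=k_0+k_1\big(X(b)-X(s)\big)+k_2\big(X(b)-X(s)\big)^2+k_3(b-s)+o(|b-s|)
\]
with real constants $k_i$. Since $X\in C^\sigma$ and $3\sigma>1$, this set is an algebra. It contains $X$ and all functions that are differentiable at $s$. Hence \emph{a controlled function belongs to $\mathcal E_s$ for almost every $s$.}

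The expression created by focusing is
\[
J(b)=\int_{-\ell}^\ell\frac{(X(a)-X(b))^2}{a-b}\,da.
\]

\begin{lem}\label{rough}
Almost surely, $J\notin\mathcal E_s$ for almost every $s$.
\end{lem}
\begin{proof}
We may assume that $X$ is a Brownian motion. Fix $s$, let $\epsilon=1/n$ be small, and set
\[
x(\alpha)=\epsilon^{-1/2}\big(X(s+\epsilon\alpha)-X(s)\big).
\]
Choose, as a Borel function of $x(0),\dots,x(4)$, a unit vector $(\lambda_j)_{0\le j\le4}$ orthogonal to the four vectors $(1)_j$, $(j)_j$, $(x(j))_j$ and $(x(j)^2)_j$. Set
\[
T_\epsilon(s)=\frac1\epsilon\sum_{j=0}^4\lambda_jJ(s+\epsilon j)=\int_{(-\ell-s)/\epsilon}^{(\ell-s)/\epsilon}\ \sum_{j=0}^4\lambda_j\frac{(x(\alpha)-x(j))^2}{\alpha-j}\,d\alpha.
\]
If $J\in\mathcal E_s$, then $T_\epsilon(s)\to0$.

Condition on the values of $x$ outside $(5,6)$. Then $T_\epsilon(s)$ is a constant plus the contribution $\mathcal Q$ of the interval $(5,6)$. This contribution is a polynomial of degree two in the Brownian bridge $\mathsf b$ on $[5,6]$, with quadratic part
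\[
\int_5^6\mathsf b(\alpha)^2\sum_j\frac{\lambda_j}{\alpha-j}\,d\alpha.
\]
The rational function here is not identically zero. So $\mathcal Q$ is a nonconstant polynomial along some Cameron-Martin direction, and its conditional law has no atoms. That law depends only on $x(0),\dots,x(6)$. Therefore
\[
\P(|T_\epsilon(s)|\le\delta)\le\omega(\delta):=\E\sup_{k\in\R}\P\big(|\mathcal Q-k|\le\delta\mid x(0),\dots,x(6)\big).
\]
The function $\omega$ does not depend on $\epsilon$, and $\omega(\delta)\to0$ as $\delta\to0$. By Fatou's lemma, $\P(T_\epsilon(s)\to0)=0$. We conclude by Fubini's theorem.
\end{proof}

The next statement is deterministic.

\begin{prop}\label{uc}
Let $X\in C^\sigma$, with $X(-\ell)=0$, be such that $J\notin\mathcal E_s$ for almost every $s$. Let $c^+$ and $c^-$ be controlled, and assume that
\begin{equation}\label{match}
\int_{-\ell}^\ell c^+(b)\,\eta^h[\ell,b]\,db=\int_{-\ell}^\ell c^-(a)\,h(a)\,da
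\end{equation}
for all $h$ in a subset of $C_c^\infty(-\ell,\ell)$ that is dense in $H_0^1(-\ell,\ell)$. Then $c^+=c^-=0$.
\end{prop}

\begin{proof}
\textbf{Step 1: A linearized solution joining the two gradients.}
The function $\xi(b)=-\int_b^\ell c^+$ belongs to $C^\sigma([-\ell,\ell])$ by H\"older's inequality, and $\xi'=c^+\in C^\sigma_{loc}(-\ell,\ell)$. The time-reversed problem (T) provides $\chi\in\mathcal B(\mathcal T)$ such that
\[
\chi_{ab}=-V\chi,\qquad\chi[\ell,\cdot]=\xi,\qquad\chi-\big(\xi(b)-\xi(a)\big)\in C^1(\mathcal T).
\]
Both $\partial_a(\eta^h\chi_b)$ and $\partial_b(\chi\eta^h_a)$ equal the integrable function $\eta^h_a\chi_b-V\eta^h\chi$. Integrate them over $\mathcal T$. Since $\eta^h$ and $\chi$ vanish on the axis, we get
\[
\int c^+(b)\,\eta^h[\ell,b]\,db=-\int\chi[a,-\ell]\,h'(a)\,da.
\]
With \eqref{match}, this gives $\chi_a[\cdot,-\ell]=c^-$.

Extend $v$ and $\chi$ to the square $[-\ell,\ell]^2$ as odd functions under the exchange of $a$ and $b$. From now on $r=a-b$ takes both signs. Write $v=X(a)-X(b)+w$. Then
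\begin{equation}\label{derivs}
w_b[a,b]=-\int_{-\ell}^af(v)[a',b]\,da',\qquad\chi_b[a,b]=c^+(b)+\int_a^\ell(V\chi)[a',b]\,da'.
\end{equation}
By oddness, $\chi_b[-\ell,b]=-c^-(b)$. Hence
\begin{equation}\label{ray}
\mathcal I(b):=\int_{-\ell}^\ell(V\chi)[a,b]\,da=-c^+(b)-c^-(b).
\end{equation}
In particular, $\mathcal I\in\mathcal E_s$ for almost every $s$.

\medskip
\textbf{Step 2: Regularity at the axis.}
Let $\beta=1/5$, so that $1-2\sigma<\beta<3\sigma-1$. Both integrands in \eqref{derivs} have the form $g_1g_2g_3/r^2$, where the $g_i$ are $C^\sigma$ and vanish on the diagonal. The integral of such a function in $a$, over an interval of length $\delta$, is $O(\delta^{3\sigma-1})$. Translation by $(\delta,\delta)$ preserves $r$, and changes the function by at most
\[
C|r|^{2\sigma-2}\min(\delta,|r|)^\sigma\le C\delta^\beta|r|^{3\sigma-\beta-2},
\]
which is integrable in $r$. Therefore $w_b$ and $\chi_b$ are $C^\beta$ on $[-\ell,\ell]\times I_0$, for every compact interval $I_0\subset(-\ell,\ell)$.

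Set $m=\chi/r$ and $n=w/r$. We have
\[
m[a,b]=-\frac1{a-b}\int_b^a\chi_b[a,b']\,db',\qquad m_b=\frac{\chi_b+m}r,
\]
and similar formulas for $n$. Thus, on $[-\ell,\ell]\times I_0$,
\begin{equation}\label{mn}
m,n\in C^\beta,\qquad|m_b|+|n_b|\le C|r|^{\beta-1}.
\end{equation}

\medskip
\textbf{Step 3: Expansion of the ray integral.}
Fix $s\in(-\ell,\ell)$. We claim that
\begin{equation}\label{expansion}
\mathcal I-3\,m[s,s]\,J\in\mathcal E_s.
\end{equation}
Expanding $v^2$, we have
\[
\frac13\mathcal I(b)=\int\frac mr\big(X(a)-X(b)\big)^2da+2\int mn\big(X(a)-X(b)\big)\,da+\int mn^2r\,da.
\]
By \eqref{mn}, the integrals $\int mn\,da$, $\int mnX(a)\,da$ and $\int mn^2r\,da$ are $C^1$ functions of $b$. So the last two terms belong to $\mathcal E_s$. The first term equals $m[s,s]J(b)+\mathcal R(b)$, where
\[
\mathcal R(b)=\int q[a,b]\big(X(a)-X(b)\big)^2da,\qquad q=\frac{m-m[s,s]}r.
\]

Define $\mathcal R_0$ in the same way, with $q[a,s]$ in place of $q[a,b]$. Since $|q[a,s]|\le C|a-s|^{\beta-1}$, the function $\mathcal R_0$ is a quadratic polynomial in $X(b)$ with constant coefficients. So $\mathcal R_0\in\mathcal E_s$.

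Let $\epsilon=|b-s|$. The region $|a-s|\le2\epsilon$ contributes $O(\epsilon^{\beta+2\sigma})=o(\epsilon)$ to both $\mathcal R(b)$ and $\mathcal R_0(b)$. In the region $|a-s|>2\epsilon$, \eqref{mn} gives
\[
\Big|\frac{q[a,b]-q[a,s]}{b-s}\Big|\big(X(a)-X(b)\big)^2\le C|a-s|^{\beta+2\sigma-2}.
\]
The right side is integrable, because $\beta+2\sigma>1$. By dominated convergence, $(\mathcal R(b)-\mathcal R_0(b))/(b-s)$ has a finite limit as $b\to s$. Hence $\mathcal R\in\mathcal E_s$, and \eqref{expansion} is proved.

\medskip
\textbf{Step 4: Propagation away from the axis.}
By \eqref{ray}, \eqref{expansion} and the assumption on $J$, we have $m[s,s]=0$ for almost every $s$. By continuity this holds for every $s\in(-\ell,\ell)$. So $\chi$ and $\chi_b$ both vanish on the axis, and for $-\ell<b\le a<\ell$
\[
\chi[a,b]=\iint_{b\le b'\le a'\le a}V\chi\,da'db'.
\]
Work in a smaller triangle $\{-\ell'\le b\le a\le\ell'\}$, with $\ell'<\ell$. There $|\chi|\le Cr$ and $V\le C_0r^{2\sigma-2}$. By the last identity, any bound $|\chi|\le Dr^\nu$ with $\nu\ge1$ improves to
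\[
|\chi|\le\frac{C_0D\,r^{\nu+2\sigma}}{(\nu+2\sigma)(\nu+2\sigma-1)}.
\]
Iterating, we find $\chi=0$. Hence $c^+=c^-=0$.
\end{proof}

\section{Proof of Theorem \ref{cones}}
Let $G$ be bounded, and measurable with respect to both $\F_R^+$ and $\F^-_{-R}$. Let $\Psi$ be as in Section \ref{sect_ibp}, and let $F(X)=\E[G\Psi\mid\D_R]$. Choose a countable set $\mathcal H\subset C_c^\infty(-\ell,\ell)$ that is dense in $H^1_0(-\ell,\ell)$.

Proposition \ref{gradient} gives two expressions for $\partial_hF$. So, almost surely, \eqref{match} holds for all $h\in\mathcal H$. By Lemma \ref{rough} and Proposition \ref{uc}, we have $c^\pm=0$ almost surely. Thus $\partial_hF=0$ for every $h\in\mathcal H$.

Given $X(\ell)$, the law of $X$ is equivalent to that of a Brownian bridge. The latter is ergodic under translations by a dense subspace of its Cameron-Martin space $H_0^1(-\ell,\ell)$. Hence $F$ is a function of $z=X(\ell)=v_0(R)$ alone:
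\[
\E[G\Psi\mid\D_R]=\E[G\Psi\mid z].
\]

Let $\Theta$ be bounded and $\D_R$-measurable. The Markov property of $\gamma$ and the independence of the increments of $B$ give $\E[\Theta\mid z]=\E[\Theta\mid\W_R]$. Since $\Psi$ is $\W_R$-measurable, we obtain
\[
\E[G\Psi\Theta]=\E\big[G\Psi\,\E[\Theta\mid z]\big]=\E\big[G\Psi\,\E[\Theta\mid\W_R]\big]=\E\big[\E[G\mid\W_R]\,\Psi\Theta\big].
\]
The products $\Psi\Theta$ span a dense subspace of $L^2(\mu)$. Therefore $G=\E[G\mid\W_R]$. This proves Theorem \ref{cones}, and with it Theorem \ref{main}. \qed

\end{document}
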